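# A Constant-Factor Approximation for Generalized Point-to-Point Connection

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the generalized point-to-point connection problem. The input is an undirected graph with edge costs and with positive and negative vertex charges, and the task is to buy a cheapest set of edges under which every connected component has non-negative charge. Steiner forest, $k$-MST and minimum knapsack are special cases. Hajiaghayi, Khandekar, Kortsarz and Nutov [Theory Comput. Syst., 2016] gave a logarithmic approximation, and a constant factor has been known only in special cases. We give a deterministic $(8+\varepsilon)$-approximation algorithm for all graphs and all charges.

The algorithm rounds a linear program strengthened by a sequential form of knapsack-cover inequalities. The same inequalities give an $O(d)$-approximation for $d$ commodities and an $O(\log n)$-approximation for node costs. The latter is optimal up to a constant factor unless P = NP.

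## 1 Introduction

An instance of *generalized point-to-point connection* (GP2P) consists of an undirected graph $G=(V,E)$ on $n$ vertices, a cost $c_e\ge0$ for each edge, and an integer charge $b_v$ for each vertex. A set $F\subseteq E$ is feasible if every component of $(V,F)$ has non-negative total charge. We seek a feasible set of minimum cost. If positive charges are supplies and negative charges are demands, this is the undirected fixed-charge transshipment problem with uncapacitated edges and limited supplies.

The problem combines connectivity with covering. On a star whose center is the only negative vertex, it is minimum knapsack. With charge $1-k$ at a root and $+1$ elsewhere, it is rooted $k$-MST. With charges $2^i$ and $-2^i$ on the $i$-th pair of terminals, it is Steiner forest.

Point-to-point connection goes back to Li, McCormick and Simchi-Levi [17]. When the charges sum to zero, the method of Goemans and Williamson [10] gives a 2-approximation. A surplus makes the problem harder, since one must also decide which supplies to use. For the general case, Hajiaghayi, Khandekar, Kortsarz and Nutov [13] obtained an $O(\log n)$-approximation, with better bounds when the surplus is small. Friggstad, Salavatipour and Sun [8] made the running time polynomial for charges given in binary. They also obtained constant factors in two cases: a constant number of negative vertices, and unit costs with charges $\pm1$. To our knowledge, no ratio better than $O(\log n)$ was known in general. We show that a constant is achievable.

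**Theorem 1.1.** *For every fixed $\varepsilon>0$, GP2P has a deterministic polynomial-time $(8+\varepsilon)$-approximation algorithm.*

Our plan comes from the work of Esfandiari, Hajiaghayi, Könemann, Mahini, Malec and Sanità [7] on deadline scheduling with chain precedences. They strengthen an LP by knapsack-cover inequalities, which describe what remains to be covered once a nested family of decisions has been fixed. A threshold applied to a fractional point selects one canonical family, and their rounding needs the inequalities for that family alone. A relaxed separation oracle, in the sense of Carr, Fleischer, Leung and Phillips [5], then suffices.

In our setting the threshold is applied to cuts. Given a fractional point $x$, we grow a region around each negative component for as long as $x$ has value at least $1/2$ on the region's boundary. When the value falls below $1/2$, we *repair* the component using supply inside its region. Each repair is a weighted $k$-MST problem.

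The obstacle is that repaired regions can be deeply nested, and a repair can use supply that the optimum reserves for some other demand. Bounding each repair separately would charge the same fractional edges at every level of the nesting. Our main step is a valid inequality that pays for an entire *sequence* of repairs with one copy of the objective.

Other ingredients are also borrowed. Region growing and its degree count are due to Agrawal, Klein and Ravi [1] and to Goemans and Williamson [10]. Using an LP threshold to choose between connecting a terminal and paying for it otherwise goes back to Bienstock et al. [4]. An, Singh and Svensson [2] derive cuts from failed rounding attempts in capacitated facility location. The sequential inequalities, and their use to reduce many demands to one, are our contribution.

### 1.1 Union-closed requirements and node costs

The rounding uses only one property of charges. Suppose that every non-empty vertex set is labeled *good* or *bad*, that the label can be computed in polynomial time, and that

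$$\text{the union of two disjoint good sets is good.}\tag{U}$$

The *good-components problem* asks for a cheapest edge set all of whose components are good. An *$\alpha$-repair algorithm* is an $\alpha$-approximation for completing a partial solution that has one bad component (Definition 2.1).

**Theorem 1.2.** *A good-components problem that satisfies (U) and has an $\alpha$-repair algorithm has a polynomial-time $(2\alpha+4)$-approximation algorithm.*

For example, charges may be vectors in $\mathbb Z^d$, with a set being good if its total is non-negative in every coordinate.

**Corollary 1.3.** *For every fixed $\varepsilon>0$, GP2P with $d$ commodities has a polynomial-time $((4+\varepsilon)d+4)$-approximation algorithm.*

In *node-weighted* GP2P the costs are on vertices. We must choose a cheapest set $U$ that contains all negative vertices, such that every component of $G[U]$ has non-negative charge.

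**Theorem 1.4.** *Node-weighted GP2P has a polynomial-time $O(\log n)$-approximation algorithm. It has no polynomial-time $o(\log n)$-approximation algorithm unless P = NP.*

Appendix A proves Theorem 1.4. Appendix B shows that the ordinary cut relaxation has integrality gap $\Omega(n)$.

## 2 Notation

Sections 3 and 4 treat an arbitrary good-components problem satisfying (U). We scale the costs to integers and assume that the instance is feasible. A *component of $F\subseteq E$* is the vertex set of a connected component of $(V,F)$, possibly a single vertex.

For $S\subseteq V$, let $E(S)$ be the set of edges inside $S$, and let $\delta(S)$ be the set of edges meeting both $S$ and $V\setminus S$. For a vector $a$ and a set $F$ we write $a(F)=\sum_{e\in F}a_e$, and we write $a\cdot x=\sum_e a_ex_e$.

**Definition 2.1.** A *residual instance* is a pair $(S,F)$ with $S\subseteq V$ and $F\subseteq E$, such that $F\cap\delta(S)=\emptyset$ and exactly one component of $F$ inside $S$ is bad. A *repair* of $(S,F)$ is a set $R\subseteq E(S)$ such that all components of $F\cup R$ inside $S$ are good. Given a residual instance that has a repair, an *$\alpha$-repair algorithm* finds, in polynomial time, a repair of at most $\alpha$ times the minimum cost.

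We take $\alpha\ge1$ to be a rational number of polynomial encoding length.

## 3 An integer programming formulation

The program has a binary variable $x_e$ for each edge. Its constraints rest on two observations.

**Observation 3.1.** *Every superset of a feasible edge set is feasible. A residual instance $(S,F)$ has a repair if and only if all components of $G[S]$ are good.*

Both statements follow from (U), because adding edges only merges components. For the second, take $R=E(S)$.

**Observation 3.2.** *Let $(S,F)$ be a residual instance. Suppose that $F\cup X$ is feasible and $X\cap\delta(S)=\emptyset$. Then $X\cap E(S)$ is a repair of $(S,F)$. Moreover, $F\cup R\cup(X\setminus E(S))$ is feasible for every repair $R$.*

*Proof.* No edge of $F\cup X$ leaves $S$. Its components inside $S$ are therefore those of $F\cup(X\cap E(S))$, which gives the first claim. No edge of $F\cup R\cup(X\setminus E(S))$ leaves $S$ either. This set agrees with $F\cup R$ inside $S$ and with $F\cup X$ outside $S$, so all its components are good. ∎

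**(C1) Leaving a set that cannot be repaired.** A feasible solution that avoids $\delta(S)$ partitions every component of $G[S]$ into good sets. By (U), the following constraints are therefore valid:

$$x(\delta(S))\ge1\qquad\text{whenever $G[S]$ has a bad component.}\tag{C1}$$

**(C2) Paying for a sequence of repairs.** The second family is indexed by histories of a partial solution.

**Definition 3.3.** A *repair sequence* is a list $(S_i,F_i,R_i)$, $i=1,\dots,m$, in which $(S_i,F_i)$ is a residual instance, $R_i$ is a repair of it, and $F_i\cup R_i\subseteq F_{i+1}$ for $i<m$.

Take any repair sequence and any vector $a\in\mathbb R_{\ge0}^E$. Take numbers $\Theta_i\ge0$ such that every repair $R$ of $(S_i,F_i)$ has $a(R)\ge\Theta_i$. We impose

$$a\cdot x\;\ge\;\sum_{i=1}^m\Theta_i\bigl(1-x(\delta(S_i))\bigr).\tag{C2}$$

This family contains the knapsack-cover inequalities. Consider a star with charge $-D$ at the center and charge $p_e\ge0$ at the leaf of edge $e$. Let $m=1$, $S_1=V$ and $\Theta_1=D-p(F_1)>0$. Put $a_e=0$ on $F_1$ and $a_e=\min\{p_e,\Theta_1\}$ elsewhere. Then (C2) reads $\sum_{e\notin F_1}\min\{p_e,\Theta_1\}x_e\ge\Theta_1$.

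In general the sets $S_i$ may overlap, and yet the left side of (C2) counts each edge only once.

**Lemma 3.4.** *The incidence vector $x$ of every feasible set $X$ satisfies (C2).*

*Proof.* Let $I=\{i: X\cap\delta(S_i)=\emptyset\}$. Terms of (C2) with $i\notin I$ are non-positive, so it suffices to prove $a(X)\ge\sum_{i\in I}\Theta_i$.

Put $X_1=X$. For $i\notin I$ let $X_{i+1}=X_i$. For $i\in I$ let

$$Z_i=X_i\cap E(S_i),\qquad X_{i+1}=X_i\setminus Z_i.$$

We claim that $F_i\cup X_i$ is feasible for every $i\le m$. For $i=1$ this is Observation 3.1. Suppose that it holds for some $i<m$. Then $F_i\cup R_i\cup X_{i+1}$ is feasible, by Observation 3.1 if $i\notin I$ and by Observation 3.2 if $i\in I$. Its superset $F_{i+1}\cup X_{i+1}$ is feasible as well, which proves the claim.

For $i\in I$, Observation 3.2 now shows that $Z_i$ is a repair of $(S_i,F_i)$, and hence $a(Z_i)\ge\Theta_i$. The sets $Z_i$ are disjoint subsets of $X$, so summing completes the proof. ∎

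We obtain the relaxation

$$\min\{c\cdot x:\ \text{(C1)},\ \text{(C2)},\ x\in[0,1]^E\}.\tag{P}$$

## 4 Rounding the relaxation

The procedure in this section accepts any rational $x\in[0,1]^E$. It either rounds $x$ or finds a constraint of (P) that $x$ violates.

The procedure maintains a partition of $V$ into *regions*, a forest $T$ whose components are the regions, and a set $F$ of bought edges. Edges of $T$ need not be bought. A region is *active* if it contains a bad component of $F$. Each active region has a distinguished vertex, its *leader*. We also maintain numbers $y_S\ge0$, and call an edge $e$ *tight* if its *load* $\sum_{S:e\in\delta(S)}y_S$ equals $c_e$.

Initially $T=F=\emptyset$, $y=0$, and the regions are singletons. The leaders are the vertices $v$ for which $\{v\}$ is bad.

> While an active region exists, perform the first applicable step.
>
> **Repair step.** Suppose that some active region $S$ has $x(\delta(S))<1/2$. If $G[S]$ has a bad component, stop and report (C1) for $S$. Otherwise compute a repair $R$ of $(S,F)$ with the $\alpha$-repair algorithm, record the triple $(S,F,R)$, and add $R$ to $F$. The region becomes inactive and loses its leader.
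>
> **Growth step.** Raise $y_S$ for all active regions $S$ by the least common amount, possibly zero, after which some edge $e$ leaving an active region is tight. Add $e$ to $T$ and merge the two regions it joins. If both were active, add to $F$ the path in $T$ between their leaders. The merged region keeps one of the old leaders if it is active, and none otherwise.

**Lemma 4.1.** *The procedure is well defined and performs at most $2n$ steps. Throughout its execution:*

1. *every edge of $F$ lies inside a region;*
2. *every active region contains exactly one bad component of $F$, and this component contains the leader;*
3. *every current leader has been a leader since the start;*
4. *the load of every edge is at most its cost.*

*The recorded triples form a repair sequence.*

*Proof.* The four statements hold initially. In a repair step, statements 1 and 2 show that $(S,F)$ is a residual instance. If the procedure does not stop, a repair exists by Observation 3.1. It lies inside $S$ and leaves no bad component there, so all four statements persist.

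In a growth step every active region has $x(\delta(S))\ge1/2$. Its boundary is therefore non-empty, and some edge becomes tight. Growth stops at the first tight edge, which preserves statement 4. Any path that is bought lies in the merged region, which preserves statement 1.

If only one of the two regions was active, then $F$ is unchanged. If both were active, the path joins their two bad components, and possibly some good ones, into one component containing both leaders. The other components are unchanged. This preserves statement 2. No step creates a leader, which gives statement 3.

Each growth step removes a region and each repair step removes a leader, so there are at most $2n$ steps. Finally, $F$ only grows, so the recorded triples satisfy Definition 3.3. ∎

Suppose that the procedure ends without reporting (C1). No bad component remains, so $F$ is feasible. Let $(S_i,F_i,R_i)$, $i=1,\dots,m$, be the recorded triples, and let $B\subseteq T$ be the union of the paths bought in growth steps. Then $F=B\cup R_1\cup\dots\cup R_m$. We first bound the cost of $B$.

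**Lemma 4.2.** $c(B)\le4\,c\cdot x$.

*Proof.* An edge is tight when it enters $T$, and it receives no load afterwards. Hence

$$c(B)=\sum_S y_S\,|B\cap\delta(S)|.\tag{1}$$

Fix a growth step and consider the regions at its start. Each spans a subtree of the final forest $T$. After contracting these regions, the edges of $B$ between different regions therefore form a forest $H$.

We claim that no inactive region has degree one in $H$. Paths bought in earlier steps lie inside regions, so every edge of $H$ belongs to a path bought in this step or later. By Lemma 4.1(3), both ends of that path are leaders at the start of this step, and thus lie in active regions. If the path enters an inactive region, it must leave by another edge. This proves the claim.

Delete the isolated nodes of $H$. The remaining forest has average degree at most two, and its inactive nodes have degree at least two. The degrees of the active regions therefore sum to at most twice the number of active regions. Multiply this inequality by the amount of growth in the step and sum over all growth steps. By (1),

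$$c(B)\le2\sum_Sy_S.$$

A set with $y_S>0$ has $x(\delta(S))\ge1/2$. Lemma 4.1(4) now gives

$$\frac12\sum_Sy_S\le\sum_Sy_S\,x(\delta(S))=\sum_ex_e\sum_{S:e\in\delta(S)}y_S\le c\cdot x.\qquad\blacksquare$$

One inequality pays for all the repairs. Every repair of $(S_i,F_i)$ costs at least $c(R_i)/\alpha$. We may therefore take $a=c$ and $\Theta_i=c(R_i)/\alpha$ in (C2). With the recorded triples held fixed, this gives the *canonical inequality* of the run:

$$c\cdot x\;\ge\;\frac1\alpha\sum_{i=1}^mc(R_i)\bigl(1-x(\delta(S_i))\bigr).\tag{C2$'$}$$

**Theorem 4.3.** *Given a rational $x\in[0,1]^E$, we can find in polynomial time either a constraint (C1) or (C2′) that $x$ violates, or a feasible set $F$ with $c(F)\le(2\alpha+4)\,c\cdot x$.*

*Proof.* Run the procedure. If it reports (C1) for $S$, then $x(\delta(S))<1/2$ and this constraint is violated. Otherwise test (C2′), and return it if it fails.

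If it holds, then $x(\delta(S_i))<1/2$ for all $i$ implies $\sum_ic(R_i)\le2\alpha\,c\cdot x$. Adding the bound of Lemma 4.2 proves the theorem. ∎

Using exact repairs, without regard to running time, gives the following bound.

**Corollary 4.4.** *The integrality gap of (P) is at most 6.*

## 5 Solving LP (P)

It remains to compute repairs for GP2P and to find a cheap point on which the rounding succeeds.

### 5.1 Computing repairs

We use Garg's theorem [9]: given a graph with non-negative edge costs and an integer $k$, one can find in polynomial time a tree on at least $k$ vertices whose cost is at most twice the minimum.

This also gives a 2-approximation for the cheapest tree of total prize at least $k\ge1$, when the prizes $\pi(v)$ are polynomially bounded non-negative integers. Attach $(n+1)\pi(v)$ leaves to each vertex $v$ by edges of cost zero, and ask for $(n+1)k$ vertices. A tree of prize at most $k-1$ extends to at most $(n+1)(k-1)+n<(n+1)k$ vertices, so the two problems are equivalent.

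The extension of $k$-MST algorithms to prizes is due to Johnson, Minkoff and Phillips [14]. Our charges are in binary and the demand must be met in full, so we include a black-box reduction. Its first guess is borrowed from Arora and Karakostas [3].

**Lemma 5.1.** *For every fixed rational $\varepsilon>0$, GP2P has a $(2+\varepsilon)$-repair algorithm.*

*Proof.* Let $(S,F)$ be a residual instance that has a repair. Contract the components of $F$ in $G[S]$. Let $r$ be the bad component, let $-\Delta$ be its charge, and put $p(r)=0$. Every other vertex $v$ gets its charge as its prize $p(v)\ge0$. An edge set is a repair exactly when the component it forms around $r$ has prize at least $\Delta$. Thus some optimal repair is a tree $T^*$ containing $r$. We identify trees with their vertex sets when summing prizes.

Walk around $T^*$ from $r$, traversing each edge twice. Mark $r$, and mark the current vertex whenever the distance walked since the last mark exceeds $\varepsilon c(T^*)$. This yields a set $W\subseteq T^*$ of at most $1+2/\varepsilon$ vertices. The largest distance $\rho$ from a vertex of $T^*$ to $W$ is at most $\varepsilon c(T^*)$. Guess $W$ and $\rho$, and let $Z\supseteq T^*$ be the set of vertices within distance $\rho$ of $W$.

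Next guess a vertex $z$ of largest prize in $Z\setminus T^*$, and put $\mu=p(z)$. If there is no such vertex, put $\mu=0$. The set

$$A=W\cup\{v\in Z:p(v)>\mu\}$$

is contained in $T^*$. Define

$$\pi(v)=\begin{cases}n^2+1&\text{if }v\in A,\\ \lfloor n\,p(v)/\mu\rfloor&\text{if }\mu>0\text{ and }v\in Z\setminus(A\cup\{z\}),\\ 0&\text{otherwise.}\end{cases}$$

Guess the polynomially bounded number $\pi(T^*)$, and compute a tree $T'$ with $\pi(T')\ge\pi(T^*)$ and $c(T')\le2c(T^*)$. The vertices outside $A$ have total $\pi$-prize at most $n^2$. Hence $A\subseteq T'$ and $\pi(T'\setminus A)\ge\pi(T^*\setminus A)$. In particular $T'$ contains $W$, and so it contains $r$.

If $\mu=0$, then $p(T')\ge p(A)=p(T^*)$ and $T'$ is a repair. Otherwise

$$p\bigl(T'\setminus(A\cup\{z\})\bigr)\ge\frac\mu n\,\pi(T'\setminus A)\ge\frac\mu n\,\pi(T^*\setminus A)\ge p(T^*\setminus A)-\mu.$$

Add a shortest path from $W$ to $z$. Since $z\notin A$ has prize $\mu$, the resulting connected subgraph has prize at least $p(T^*)\ge\Delta$. Its cost is at most $2c(T^*)+\rho\le(2+\varepsilon)c(T^*)$.

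There are $n^{O(1/\varepsilon)}$ guesses. We try them all and return the cheapest outcome that is a repair. ∎

### 5.2 Solving the relaxation

We do not need to optimize over (P) exactly. As in [5, 7], the rounding serves as a relaxed separation oracle.

We use the ellipsoid method in the following form [11, Chapter 6]. Suppose that a polytope is defined by inequalities of encoding length at most $\varphi$ and is given by a separation oracle. One can then find a point in it, or conclude that it is empty, in oracle-polynomial time in $\varphi$ and the dimension. The polytope need not be full-dimensional.

*Proof of Theorem 1.2.* For an integer $\beta\in[0,c(E)]$, let $K_\beta$ be the set of points $x\in[0,1]^E$ that satisfy $c\cdot x\le\beta$, all constraints (C1), and all inequalities (C2′) that arise from some run of the procedure. Each inequality (C2′) has $m\le n$ and integers $c(R_i)\le c(E)$. Its encoding length is therefore polynomial in the input size, regardless of the point that produced it. By the validity of (C1) and Lemma 3.4, $K_\beta$ is non-empty whenever $\beta\ge\mathrm{OPT}$.

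Run the ellipsoid method on $K_\beta$. At a query point $x$, first check the bounds $0\le x\le1$ and $c\cdot x\le\beta$, and then apply Theorem 4.3. Any violated inequality is a correct answer for the separation oracle. If Theorem 4.3 returns a solution instead, stop. That solution costs at most $(2\alpha+4)\beta$. If the ellipsoid method itself outputs a point of $K_\beta$, then Theorem 4.3 must return such a solution on that point.

In polynomial time we thus either find a solution of cost at most $(2\alpha+4)\beta$, or learn that $K_\beta=\emptyset$ and hence $\beta<\mathrm{OPT}$.

Now use binary search. Maintain integers $\ell<u$, with $\ell<\mathrm{OPT}$, and a solution of cost at most $(2\alpha+4)u$. Start with $\ell=-1$, $u=c(E)$ and the solution $E$. When $u=\ell+1$ we have $u\le\mathrm{OPT}$, as required. ∎

*Proof of Theorem 1.1.* Sets of non-negative charge satisfy (U). Apply Theorem 1.2 with the repair algorithm of Lemma 5.1, run with accuracy at most $\varepsilon/2$. ∎

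*Proof of Corollary 1.3.* Property (U) holds coordinatewise. In a residual instance, all components in $S$ except the bad one are non-negative in every coordinate. Apply Lemma 5.1, with accuracy at most $\varepsilon/2$, to each coordinate in which the bad component is negative. The union of the outputs is a repair.

An optimal repair is feasible for each of these one-coordinate problems, so this is a $(2+\varepsilon/2)d$-repair algorithm. Theorem 1.2 gives the claim. ∎

## Appendix A: Node costs

This appendix proves Theorem 1.4. For the lower bound, take a node-weighted Steiner tree instance with $k\ge2$ terminals. Give one terminal charge $k-1$, the other terminals charge $-1$, and all remaining vertices charge zero. A solution must then connect all terminals. The $\Omega(\log n)$ hardness follows from that of set cover [6, 15].

**A hypergraph formulation.** Create a hypergraph with vertex set $V\cup E$, in which the elements of $E$ have charge zero. For each $v\in V$ create a hyperedge of cost $c_v$, consisting of $v$ and the edges incident to $v$.

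Suppose that we buy the hyperedges of a set $U$. Each component of $G[U]$ then becomes a hypergraph component of the same charge, and each vertex of $V\setminus U$ remains a singleton. Thus $U$ is feasible exactly when all hypergraph components are good.

Sections 2 and 3 apply to hypergraphs without change. So does the ellipsoid argument of Section 5.2, once we have a repair algorithm and a rounding procedure.

**Repairs.** In the node-weighted quota problem we are given non-negative vertex costs and prizes, a root and a quota. We seek a cheapest connected vertex set that contains the root and collects the quota. This problem has a polynomial-time $O(\log n)$-approximation, by Moss and Rabani [18] with the prize-collecting subroutine of Könemann, Sadeghian and Sanità [16].

To repair $(S,F)$, apply this algorithm to the incidence graph between the hyperedges in $E(S)$ and the components of $F$ in $S$. Hyperedges carry their costs, and good components carry their charges as prizes. The bad component is the root, and its deficit is the quota. This gives $\alpha=O(\log n)$.

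**Rounding.** We replace the growth step by a spider step in the style of [12, 15]. The procedure runs in phases until $F$ is feasible. A phase starts at time zero, with $y=0$ and with the components of $F$ as its regions. Let $k$ be the number of active regions. The phase repeats the following.

> If an active region $S$ has $x(\delta(S))<1/2$, perform the repair step of Section 4 and end the phase.
>
> Otherwise raise $y_S$ at unit rate for all active regions, until a hyperedge $e$ leaving an active region is tight. If $e$ meets only one active region, merge all regions that $e$ meets. If it meets $h\ge2$ active regions, connect their bad components using Lemma A.1 and end the phase.

**Lemma A.1.** *In the last case, the $h$ bad components can be connected at cost at most $(2h/k)\,c\cdot x$.*

*Proof.* We first show, by induction over the phase, that a vertex joining an active region at time $t$ can be connected to that region's bad component at cost at most $t$, with $F$ available for free.

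Suppose that $e$ triggers a merge at time $t$. Active regions only grow, and $e$ meets just one of them, so only that region has loaded $e$. If it first met $e$ at time $\tau$, then $c_e=t-\tau$. By induction we can reach $e$ at cost at most $\tau$. Adding $e$ reaches all new vertices, since every absorbed region is a component of $F$. This completes the induction.

Now let $e$ end the phase at time $t$, and let $\tau_1,\dots,\tau_h$ be the times at which the $h$ regions first met it. Then $c_e=\sum_i(t-\tau_i)$. Buying $e$ and the $h$ connections to it costs at most $ht$.

All $k$ active regions have grown throughout the phase, so $\sum_Sy_S=kt$. Loads do not exceed costs, and $y_S>0$ implies $x(\delta(S))\ge1/2$. The last display in the proof of Lemma 4.2 therefore gives $kt\le2\,c\cdot x$. ∎

Such a phase lowers the number of bad components by at least $h-1\ge h/2$. A phase ending in a repair lowers it by one. Initially there are at most $n$ bad components, and

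$$\frac{h-1}{k}\le\frac1k+\frac1{k-1}+\dots+\frac1{k-h+2}.$$

All applications of Lemma A.1 therefore cost at most $4H_n\,c\cdot x$ in total, where $H_n$ is the $n$-th harmonic number.

Within a phase, every region is a union of components of $F$, and every active region contains exactly one bad component. Since $F$ only grows, the repairs from all phases form a single repair sequence. Either $x$ violates its canonical inequality (C2′), or these repairs cost at most $2\alpha\,c\cdot x$.

Theorem 4.3 thus holds with factor $2\alpha+4H_n=O(\log n)$, and the argument of Section 5.2 completes the proof of Theorem 1.4. ∎

## Appendix B: LP gap example

Take a star with $2k$ edges of unit cost. Give the center charge $-k$ and each leaf charge $+1$. Every feasible solution has at least $k$ edges.

If $G[S]$ has a bad component, then $S$ contains the center and at most $k-1$ leaves, so $|\delta(S)|\ge k+1$. The point with $x_e=1/(k+1)$ on every edge therefore satisfies (C1) and costs less than 2. Without (C2), the integrality gap of (P) exceeds $k/2=\Omega(n)$.
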